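\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\oH}{\operatorname{H}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Algebraic Integral Curves]{Algebraic Integral Curves of Very General Pfaffian Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we extend Jouanolou's theorem on plane foliations to Pfaffian systems of every rank on $\PP^n$, with the optimal bound on the degrees. A very general system of degrees $d_1,\dots,d_c$ has no algebraic integral curve exactly when $\sum(d_i+1)\geq 2n-1$. Its algebraic integral curves connect all points, as in the Chow--Rashevskii theorem, exactly when $\sum(d_i+1)\leq n-1$. We also bound the locus covered by such curves in the intermediate range, treat nonlinear first order equations, and obtain contact structures without semialgebraic Legendrian arcs.
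\end{abstract}

\maketitle

\section{Introduction}

Let $\PP^n$ be the complex projective space, $n\geq 2$. A Pfaffian system of degrees $d_1,\dots,d_c\geq 0$, where $c\geq1$, is a tuple
$$\omega=(\omega_1,\dots,\omega_c),\qquad \omega_i\in \oH^0(\PP^n,\Omega^1(d_i+2)).$$
An algebraic integral curve of $\omega$ is an irreducible algebraic curve, possibly singular, on whose smooth locus every $\omega_i$ pulls back to zero. A property holds for very general $\omega$ if it holds outside a countable union of proper closed subvarieties of the space of such tuples.

Jouanolou \cite{Jo} proved that a very general form of degree at least two on $\PP^2$ has no algebraic integral curve. His theorem was extended to foliations by curves on $\PP^n$ in \cite{LS}, and on smooth projective varieties in \cite{CP}. For distributions of higher rank, the results of \cite{Jo} and \cite{CP} concern invariant subvarieties. They do not exclude integral curves, and the question for curves has a different nature. The equation $\omega=0$ is then underdetermined, and its local solutions depend on arbitrary functions. For a bracket generating distribution on a connected manifold, the Chow--Rashevskii theorem \cite{Ch} joins any two points by an integral path, and the local solutions are very flexible, see \cite{Gr} and \cite{dPS}. Does any of this flexibility survive for algebraic curves, or does Jouanolou's theorem persist in higher rank? We know of no earlier answer even for plane fields on $\PP^3$.

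The answer depends only on the integer
$$\delta=\sum_{i=1}^c(d_i+1),$$
which counts the conditions for a given line to be integral. Write $\Sigma(\omega)$ for the union of the integral lines of $\omega$, a closed subset of $\PP^n$, and $A(\omega)$ for the union of all its algebraic integral curves. Our first main result reads as follows.

\begin{thm}\label{main1}
\begin{enumerate}
\item If $\delta\leq n-1$, then for every $\omega$ any two points of $\PP^n$ are joined by a connected chain of integral lines.
\item If $n\leq\delta\leq 2n-2$ and $\omega$ is very general, then $A(\omega)$ is a countable union of closed subvarieties of dimension at most $2n-1-\delta$, and $\dim\Sigma(\omega)=2n-1-\delta$.
\item If $\delta\geq 2n-1$, then a very general $\omega$ has no algebraic integral curve.
\end{enumerate}
\end{thm}

Thus a very general Pfaffian system has an algebraic integral curve if and only if it has an integral line. No bound is placed on the degree or genus of the curve. For a single equation, part (3) applies exactly when $d_1\geq 2n-2$. Away from the lines we have a stronger estimate.

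\begin{thm}\label{main2}
Let $\delta\geq n$ and let $\omega$ be very general. Then $A(\omega)\setminus\Sigma(\omega)$ is a countable union of locally closed subvarieties of dimension at most $3n-1-2\delta$. Consequently:
\begin{enumerate}
\item if $2\delta\geq 3n-1$, every algebraic integral curve is contained in $\Sigma(\omega)$;
\item if $n\geq 3$ and $\delta=2n-2$, there are finitely many algebraic integral curves, and all of them are lines.
\end{enumerate}
\end{thm}

The method also applies to nonlinear and to partial differential equations. Fix $q\geq1$. For a $q$-plane $\Pi\subseteq\PP^n$, let $\pi_I$ be its Pl\"ucker coordinates, where $I\subseteq\{0,\dots,n\}$ and $|I|=q+1$. A first order equation of type $(d,k)$, with $d\geq0$ and $k\geq1$, is a linear combination $P$ of the monomials
\begin{equation}\label{monomial}
x_{j_1}\cdots x_{j_d}\,\pi_{I_1}\cdots\pi_{I_k},
\end{equation}
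viewed as a section of a line bundle on the variety of flags $x\in\Pi$. An algebraic solution is an irreducible closed subvariety $Y$ of dimension $q$ such that $P$ vanishes at $(y,\mathbb{T}_yY)$ for every smooth point $y$ of $Y$. Here $\mathbb{T}_yY$ is the projective tangent space. When $q=k=1$, the Koszul complex identifies these equations with the elements of $\oH^0(\PP^n,\Omega^1(d+2))$, and $\pi_{ab}$ corresponds to $x_a\,dx_b-x_b\,dx_a$.

\begin{thm}\label{main3}
Consider systems of $c$ first order equations of types $(d_i,k_i)$ for $q$-dimensional subvarieties of $\PP^n$. Assume that $q=1$ or $c=1$, and put
$$N=\sum_{i=1}^c\left(\lfloor d_i/k_i\rfloor+q\right).$$
If $q<n\leq N$, then the union of the algebraic solutions of a very general system is a countable union of closed subvarieties of dimension at most $2n-1-N$. If moreover $N\geq 2n-q$, a very general system has no algebraic solution.
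\end{thm}

We record two consequences. The first gives an effective bound on every smooth projective variety. The second shows that the Chow--Rashevskii theorem has no semialgebraic analogue.

\begin{cor}\label{projective}
Let $X$ be a smooth projective variety of dimension $n\geq2$ and let $\mathcal{L}$ be an ample and globally generated line bundle. If $\delta\geq2n-1$, a very general element of $\bigoplus_i\oH^0(X,\Omega^1_X\otimes \mathcal{L}^{d_i+2})$ has no algebraic integral curve.
\end{cor}

\begin{cor}\label{nash}
Let $M\subseteq\R^n$ be a compact Nash submanifold. Every smooth $1$-form on $M$ is a $C^\infty$ limit of polynomial $1$-forms $\beta$ such that every semialgebraic $C^1$ path tangent to $\ker\beta$ is constant. In particular, every cooriented contact structure on $M$ can be approximated by contact structures with this property.
\end{cor}

We do not claim that the bounds of Theorems \ref{main2} and \ref{main3} are optimal in general. Also, since countably many subvarieties are discarded, our argument produces no examples over number fields.

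The proof starts from a commutative algebraic group. On a torus of dimension $N$, an invariant form that is irrational with respect to the period lattice has no algebraic solution. This is a variant of the classical residue argument for logarithmic forms, see for instance \cite{Ax}. We then descend from dimension $N$ to dimension $n$ through hyperplane sections. The descent adapts the Grassmannian technique of Riedl and Yang \cite{RY1,RY2}, and its refinement is modelled on the work of Coskun and Riedl \cite{CR}. Those papers deal with hypersurfaces, and our theorems are counterparts of the results on rational curves in \cite{Cl}, \cite{Vo}, \cite{Pa} and \cite{RY1}. The principle that one equation without algebraic solutions forces the very general one to have none is used in \cite{Jo} and \cite{CP}.

Here is the plan of the article. Section \ref{families} treats limits of algebraic solutions, and Section \ref{tori} constructs the equations on tori. Section \ref{descent1} carries out the descent and proves Theorem \ref{main3}. Section \ref{descent2} refines the descent for Pfaffian systems. Integral lines are studied in Section \ref{lines}, where Theorems \ref{main1} and \ref{main2} are proved. The corollaries are deduced in Section \ref{applications}. The last section works out the cases $n=2$ and $n=3$ and compares them with earlier results.

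\section{Algebraic solutions in families}\label{families}

We will often use the fact that an irreducible complex variety is not a countable union of proper closed subvarieties.

In this section $X$ is a smooth projective variety, and $V$ is a finite-dimensional space of sections of an algebraic vector bundle on the Grassmann bundle $\Gr(q,TX)$. An algebraic solution of $P\in V$ is an irreducible closed subvariety $Y\subseteq X$ of dimension $q$ such that $P$ vanishes at $T_yY$ for all smooth points $y\in Y$. Put
$$\mathcal{I}=\{(P,x)\in V\times X \mid x\text{ lies on an algebraic solution of }P\}.$$

\begin{prp}\label{closed}
The set $\mathcal{I}$ is a countable union of closed subvarieties of $V\times X$.
\end{prp}

\begin{proof}
Fix a projective embedding of $X$. For each Hilbert polynomial of degree $q$, let $H$ be the corresponding Hilbert scheme. Consider the triples $(P,x,Y)\in V\times X\times H$ such that $Y$ is reduced and irreducible, is a solution of $P$, and contains $x$. They form a constructible set by Chevalley's theorem. Hence $\mathcal{I}$ is the union of the images of countably many irreducible locally closed sets $S$ of such triples. It suffices to show that a point $(P_0,x_0)$ in the closure of the image of $S$ belongs to $\mathcal{I}$.

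As $H$ is projective, there are a smooth connected curve $B$, a point $0\in B$ and a morphism $t\mapsto(P_t,x_t)$ from $B$ to $V\times X$, with value $(P_0,x_0)$ at $0$, which lifts to a morphism $t\mapsto(P_t,x_t,Y_t)\in S$ on $B\setminus\{0\}$. Let $\mathcal{Y}\subseteq B\times X$ be the closure of the union of the sets $\{t\}\times Y_t$, $t\neq0$. It is irreducible of dimension $q+1$ and contains $(0,x_0)$. Choose an irreducible component $Y$ of its fiber over $0$ that contains $x_0$. Then $\dim Y=q$.

On the normalization of $\mathcal{Y}$ choose a prime divisor $D$ mapping onto $Y$. At a general point of $D$ the normalization is smooth, and the finite map $D\to X$ is an immersion because the characteristic is zero. Near such a point there are analytic coordinates $(s,u)\in\C\times\C^q$ in which the map to $B$ is $t=s^e$. Write $\varphi(s,u)$ for the map to $X$. For all small $s$ the map $\varphi(s,\cdot)$ is an immersion, and for $s\neq0$ its image lies in $Y_{s^e}$. So $P_{s^e}$ vanishes on the tangent planes of $\varphi(s,\cdot)$ for $s\ne0$. Letting $s\to0$, we find that $P_0$ vanishes on the tangent planes of an open piece of $Y$. Since $Y$ is irreducible, it is a solution of $P_0$.
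\end{proof}

\section{Invariant forms on algebraic tori}\label{tori}

In this section we construct one system on $\PP^N$ that has no algebraic solution through a prescribed point. For invertible functions $z_j$ and an index set $I=\{i_1<\dots<i_q\}$, write
$$d\log z_I=\frac{dz_{i_1}}{z_{i_1}}\wedge\dots\wedge\frac{dz_{i_q}}{z_{i_q}}.$$

\begin{lem}\label{periods}
Let $Y$ be a smooth irreducible variety of dimension $q$. Let $(z_j)_{j\in B}$ be a finite family of invertible regular functions on $Y$, some $q$ of which are algebraically independent. Let $\lambda_I$, for $I\subseteq B$ with $|I|=q$, be complex numbers that are linearly independent over $\Q$. Then the form $\sum_I\lambda_I\,d\log z_I$ is not identically zero.
\end{lem}

\begin{proof}
Choose $J\subseteq B$ with $|J|=q$ such that $z_J:Y\to(\C^\times)^q$ is dominant. There is a nonzero polynomial $h$ such that $z_J$ is a finite unramified covering, of degree $e\geq1$, over $\{h\neq0\}$. Choose radii $r_j$ for which one term of $h$ is larger in absolute value than the sum of the absolute values of the others. The compact torus $\{|z_j|=r_j,\ j\in J\}$ then avoids $\{h=0\}$. Its preimage $S\subseteq Y$ is a compact $q$-manifold, which we orient by pulling back the orientation of the torus.

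The classes of the forms $dz_j/(2\pi\sqrt{-1}\,z_j)$ are integral. Hence
$$\int_S d\log z_I=(2\pi\sqrt{-1})^q\,n_I,\qquad n_I\in\Z,\qquad n_J=e.$$
Therefore $\sum_I\lambda_In_I\neq0$, and the form has nonzero integral over $S$.
\end{proof}

\begin{prp}\label{base}
With the notation of Theorem \ref{main3}, there is a system of types $(d_i,k_i)$ on $\PP^N$ with no algebraic solution through the point $(1:\dots:1)$.
\end{prp}

\begin{proof}
Put $m_i=\lfloor d_i/k_i\rfloor$, and partition $\{1,\dots,N\}$ into sets $B_i$ of size $m_i+q$. Choose numbers $\lambda_I$ that are linearly independent over $\Q$, and define
$$Q_i=\sum_{I\subseteq B_i,\ |I|=q}\lambda_I\Big(\prod_{j\in B_i\setminus I}x_j\Big)\pi_{\{0\}\cup I},
\qquad P_i=x_0^{\,d_i-k_im_i}Q_i^{\,k_i}.$$
The equation $P_i$ has type $(d_i,k_i)$. On the torus $(\C^\times)^N$ with coordinates $z_j=x_j/x_0$, it says that the invariant form $\sum_{I\subseteq B_i}\lambda_I\,d\log z_I$ pulls back to zero.

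Suppose that an algebraic solution $Y$ meets this torus. For some $i$, there are $q$ coordinates indexed by $B_i$ that are algebraically independent on $Y$. Indeed, if $c=1$ then $B_1$ contains all indices, and if $q=1$ then some coordinate is nonconstant on $Y$. This contradicts Lemma \ref{periods}, applied to the smooth locus of $Y\cap(\C^\times)^N$.
\end{proof}

\section{Descent through hyperplane sections I}\label{descent1}

We now fix $q$ and the types $(d_i,k_i)$, and let $n\geq q$ vary. Let $V_n$ be the vector space of systems of these types on $\PP^n$. It is spanned by the systems that have one monomial \eqref{monomial} as their only nonzero entry, and we call these monomials as well. The group $\GL_{n+1}(\C)$ acts on $V_n$. Let $e_0,\dots,e_n$ be the standard basis, let $p=[e_0]$, and let $G_n\subseteq \GL_{n+1}(\C)$ be the stabilizer of $e_0$. This group is connected.

Let $Z_n\subseteq V_n$ be the set of systems with an algebraic solution through $p$. It contains $0$ and is stable under $G_n$ and under scalars. By Proposition \ref{closed} it is a countable union of closed subvarieties. Consequently, if a morphism from an irreducible variety to $V_n$ has its image in $Z_n$, then the closure of the image also lies in $Z_n$. Define $a_n$ to be the least codimension of an irreducible closed subvariety of $V_n$ contained in $Z_n$.

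Let $U_n=\langle x_1,\dots,x_n\rangle$ be the space of linear forms vanishing at $p$. For $0\neq\ell\in U_n$, let $K_\ell\subseteq V_n$ be the kernel of restriction to the hyperplane $\{\ell=0\}$. Write $\rho:V_{n+1}\to V_n$ for restriction to $\{x_{n+1}=0\}$.

\begin{lem}\label{span}
The map $\rho$ is surjective, and its kernel is spanned by the monomials involving the index $n+1$. If $\ell_1,\dots,\ell_n$ is a basis of $U_n$, then $V_n=K_{\ell_1}+\dots+K_{\ell_n}$.
\end{lem}

\begin{proof}
Pullback under the projection $\C^{n+2}\to\C^{n+1}$ is a right inverse of $\rho$. Its image is spanned by the monomials that do not involve the index $n+1$, and $\rho$ kills all other monomials. This proves the first assertion.

For the second, we may use $G_n$ to assume that $\ell_j=x_j$. Each monomial has a factor $\pi_I$ with $|I|\geq2$. So it involves an index $j\geq1$, and it lies in $K_{x_j}$.
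\end{proof}

For an irreducible closed subvariety $W\subseteq Z_n$, put
$$W^+=\overline{G_{n+1}\cdot\rho^{-1}(W)}\subseteq V_{n+1}.$$
A solution of a restricted system is a solution of the original one. Hence $W^+$ is an irreducible closed subvariety of $Z_{n+1}$.

\begin{prp}\label{stepone}
If $a_{n+1}\geq1$, then $a_n\geq a_{n+1}+1$. Under the assumption that $q=1$ or $c=1$, we therefore have
\begin{equation}\label{abound}
a_n\geq N-n+1\qquad(q\leq n\leq N).
\end{equation}
\end{prp}

\begin{proof}
Take an irreducible closed $W\subseteq Z_n$ of codimension $a_n$. Then $\rho^{-1}(W)$ is irreducible of codimension $a_n$. Suppose that $W^+=\rho^{-1}(W)$. This variety is then stable under $G_{n+1}$ and under translation by $\ker\rho$. So it is stable under translation by every $K_\ell$ with $0\ne\ell\in U_{n+1}$. By Lemma \ref{span} it is all of $V_{n+1}$, which contradicts $a_{n+1}\geq1$. Hence $W^+$ is strictly larger than $\rho^{-1}(W)$, and $a_{n+1}\leq a_n-1$.

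Since $\GL_{N+1}(\C)$ is transitive on $\PP^N$, Proposition \ref{base} gives $a_N\geq1$. Now \eqref{abound} follows by descending induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Write $\mathcal{I}\subseteq V_n\times\PP^n$ as a countable union of irreducible closed subvarieties $\mathcal{I}_j$. The fiber of $\mathcal{I}_j$ over any point of $\PP^n$ lies in a $\GL_{n+1}(\C)$-translate of $Z_n$. By \eqref{abound},
$$\dim\mathcal{I}_j\leq\dim V_n-a_n+n\leq\dim V_n+2n-1-N.$$
So outside a proper closed subset of $V_n$, the fiber of $\mathcal{I}_j\to V_n$ is empty or has dimension at most $2n-1-N$. This proves the first assertion. If $N\geq2n-q$, this dimension is less than $q$, and countably many such fibers cannot cover a variety of dimension $q$.
\end{proof}

\section{Descent through hyperplane sections II}\label{descent2}

From now on we consider Pfaffian systems, so that $q=k_i=1$ and $N=\delta$. We show that the descent gains two in codimension at each step, unless an integral line passes through $p$.

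For a line $L\subseteq\PP^n$ through $p$, let $K_L\subseteq V_n$ be the kernel of restriction to $L$. In coordinates with $L=\{x_2=\dots=x_n=0\}$, the monomials that involve only the indices $0$ and $1$ restrict to a basis of $V_1$. All other monomials lie in some $K_{x_j}$ with $j\geq2$. Thus $K_L$ has codimension $\dim V_1=\delta$, and
\begin{equation}\label{KL}
K_L=\sum_{\ell\neq 0,\ \ell|_L=0}K_\ell .
\end{equation}
By Lemma \ref{span}, $K_L+K_{L'}=V_n$ for distinct lines $L,L'$ through $p$.

Let $\Lambda_n\subseteq Z_n$ be the union of the spaces $K_L$. It is closed, and it is stable under $G_n$ and under scalars. Define $b_n$ to be the least codimension of an irreducible closed subvariety of $Z_n$ that is not contained in $\Lambda_n$. Put $b_n=\infty$ if there is no such subvariety.

\begin{lem}\label{noline}
If $n<\delta$ and $W\subseteq Z_n$ is an irreducible closed subvariety not contained in $\Lambda_n$, then $W^+$ is not contained in $\Lambda_{n+1}$.
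\end{lem}

\begin{proof}
Take $\omega\in W\setminus\Lambda_n$. No element of $\rho^{-1}(\omega)$ has an integral line through $p$ inside $\{x_{n+1}=0\}$. The other lines through $p$ form a family of dimension $n$. On each such line $L$ the form $\pi_{0,n+1}$ is nonzero. Its multiples by homogeneous polynomials show that $\ker\rho\to V_{n+1}/K_L$ is surjective. So the elements of $\rho^{-1}(\omega)$ for which $L$ is integral form an affine subspace of codimension $\delta>n$. These subspaces do not cover $\rho^{-1}(\omega)$.
\end{proof}

\begin{lem}\label{tangent}
Let $n\geq2$ and let $W\subseteq Z_n$ be an irreducible closed subvariety of codimension $a\geq2$. Suppose that $W^+$ has codimension at least $a-1$. Then for every smooth point $\omega\in W$ there is a unique line $L(\omega)$ through $p$ such that $K_{L(\omega)}\subseteq T_\omega W$.
\end{lem}

\begin{proof}
For $\ell\in U_n$, let $g_\ell\in G_{n+1}$ be the map $(x,x_{n+1})\mapsto(x,x_{n+1}+\ell(x))$. For $\eta\in V_{n+1}$ put
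$$D_\ell\eta=\frac{d}{dt}\Big|_{t=0}\rho(g_{t\ell}^*\eta)\in V_n.$$
This expression is bilinear in $\ell$ and $\eta$. For $\ell\ne0$ we have
\begin{equation}\label{tilt}
K_\ell\subseteq D_\ell(\ker\rho).
\end{equation}
To see this we may assume that $\ell=x_n$. Given a monomial that involves the index $n$, replace one occurrence of that index by $n+1$. The result lies in $\ker\rho$, and $D_{x_n}$ sends it back to the given monomial.

Let $\tilde\omega\in V_{n+1}$ be the pullback of $\omega$ under the projection, so that $D_\ell\tilde\omega=0$. For $\eta\in\ker\rho$, consider the linear map
$$M_\eta:U_n\to V_n/T_\omega W,\qquad \ell\mapsto D_\ell\eta \bmod T_\omega W.$$
The differential of the action map $G_{n+1}\times\rho^{-1}(W)\to V_{n+1}$ at $(1,\tilde\omega+\eta)$ has rank at least $\dim\rho^{-1}(W)+\operatorname{rank}M_\eta$. By our hypothesis on $W^+$, every $M_\eta$ has rank at most one.

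If two maps of rank one have a sum of rank at most one, they have the same image or the same kernel. It follows that the nonzero members of the linear space $\{M_\eta\}$ all have the same image or all have the same kernel. By \eqref{tilt} and Lemma \ref{span}, their images span $V_n/T_\omega W$, which has dimension $a\geq2$. So they have a common kernel. This hyperplane of $U_n$ consists of the forms vanishing on some line $L$ through $p$. By \eqref{KL} and \eqref{tilt}, $K_L\subseteq T_\omega W$. The line is unique because $K_L+K_{L'}=V_n$ for $L'\neq L$.
\end{proof}

\begin{prp}\label{steptwo}
If $2\leq n<\delta$, then $b_n\geq b_{n+1}+2$. Consequently
\begin{equation}\label{bbound}
b_n\geq2(\delta-n)+1\qquad(2\leq n\leq\delta).
\end{equation}
\end{prp}

\begin{proof}
We may assume that $b_n$ is finite. Choose an irreducible closed $W\subseteq Z_n$ of codimension $a=b_n$ that is not contained in $\Lambda_n$. By the minimality of $a$, the variety $W$ is stable under $G_n$ and under scalars. By \eqref{abound}, $a\geq\delta-n+1\geq2$. In view of Lemma \ref{noline}, it is enough to show that $W^+$ has codimension at most $a-2$. Suppose that this fails.

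Lemma \ref{tangent} then gives a map $\omega\mapsto L(\omega)$ on the smooth locus of $W$. It is equivariant under $G_n$ and invariant under scalars. Its graph is algebraic, so it is a morphism on a dense open subset. Fix a point $\omega\notin\Lambda_n$ in that subset. Choose coordinates such that $L=L(\omega)$ is $\{x_2=\dots=x_n=0\}$.

The lines through $p$ near $L$ are
$$L_u=\{x_j=u_jx_1\ \text{for}\ 2\leq j\leq n\},\qquad u\in\C^{n-1}.$$
Let $r_u:V_n\to V_1$ be restriction to $L_u$, in the coordinates $x_0,x_1$. For $\omega'\in W$ near $\omega$, write $L(\omega')=L_{u(\omega')}$. Let $\lambda:T_\omega W\to\C^{n-1}$ be the differential of $u$ at $\omega$.

We claim that $\lambda$ vanishes on $K_L$. Let $f$ be a holomorphic submersion to $\C^a$, defined near $\omega$, whose zero set is $W$. For $\omega'\in W$ near $\omega$, the differential $df_{\omega'}$ kills $\ker r_{u(\omega')}$. Therefore
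$$df_{\omega'}=C(\omega')\circ r_{u(\omega')},$$
where $C(\omega'):V_1\to\C^a$ is surjective and depends holomorphically on $\omega'$. Define
$$\Phi:K_L\to\Hom(\C^{n-1},\C^a),\qquad
\Phi(w)\xi=C(\omega)\Big(\frac{d}{dt}\Big|_{t=0}r_{t\xi}(w)\Big).$$
The map $\Phi$ is surjective, since $r_u$ sends $F(x_0,x_1)\pi_{0j}$ to $u_jF(x_0,x_1)\pi_{01}$.

Differentiate the formula for $df$ in a direction $v\in K_L\subseteq T_\omega W$, and evaluate on $w\in K_L$. As $r_0(w)=0$, we obtain $d^2f_\omega(v,w)=\Phi(w)\lambda(v)$. The symmetry of second derivatives gives
$$\Phi(w)\lambda(v)=\Phi(v)\lambda(w)\qquad(v,w\in K_L).$$
Let $R=\lambda(K_L)$. By this identity, the surjection $K_L\to\Hom(R,\C^a)$ induced by $\Phi$ kills $K_L\cap\ker\lambda$. Hence $a\dim R\leq\dim R$. Since $a\geq2$, we get $R=0$, as claimed.

The map $\lambda$ is surjective, because $G_n$ is transitive on the lines through $p$. So $\ker\lambda$ has codimension $a+n-1\geq\delta$ in $V_n$. It contains $K_L$, which has codimension $\delta$, and therefore $\ker\lambda=K_L$. On the other hand, $L(t\omega)=L(\omega)$ for $t\neq0$, so the vector $\omega$ lies in $\ker\lambda$. Thus $\omega\in K_L\subseteq\Lambda_n$, a contradiction.

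Finally, $b_\delta\geq a_\delta\geq1$, and \eqref{bbound} follows by descending induction.
\end{proof}

\section{Integral lines}\label{lines}

In this section we show that integral lines make the bounds of Theorem \ref{main1} sharp, and we complete the proofs of the first two theorems. Let $\mathbb{G}$ be the Grassmannian of lines in $\PP^n$, which has dimension $2n-2$, and let $\mathcal{S}$ be its tautological subbundle. Restricting $\omega$ to lines defines a section of
$$\mathcal{E}=\bigoplus_{i=1}^c\mathrm{Sym}^{d_i}\mathcal{S}^\vee\otimes\det\mathcal{S}^\vee,$$
whose zeros are the integral lines. The bundle $\mathcal{E}$ has rank $\delta$ and is generated by the sections that come from $V_n$. It is ample, being the tensor product of a globally generated bundle and an ample line bundle.

\begin{lem}\label{existence}
Let $\omega$ be arbitrary. If $\delta\leq n-1$, then $\Sigma(\omega)=\PP^n$. If $n\leq\delta\leq2n-2$, then $\dim\Sigma(\omega)\geq2n-1-\delta$.
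\end{lem}

\begin{proof}
By \cite{FL}, every section of an ample vector bundle of rank $\delta$ on an irreducible projective variety of dimension at least $\delta$ has a zero. Put $s=\max(0,\delta-n+1)$, so that $s\leq n-1$. The lines meeting a given $s$-plane form an irreducible closed subvariety of $\mathbb{G}$ of dimension $n-1+s\geq\delta$. So the closed set $\Sigma(\omega)$ meets every $s$-plane, and its dimension is at least $n-s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Parts (2) and (3) follow from Theorem \ref{main3}, with $N=\delta$, and Lemma \ref{existence}.

For part (1), Lemma \ref{existence} provides an irreducible closed family of integral lines that covers $\PP^n$. By Campana's quotient theorem (\cite{Ca}, see also \cite[Section IV.4]{Ko}), there are a dense Zariski open set $X^0\subseteq\PP^n$ and a proper surjective morphism $f:X^0\to T$ whose very general fibers are the equivalence classes for connection by chains of these lines. Shrinking $T$, we may assume that $f$ is flat.

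Suppose that $\dim T>0$. Choose a fiber $f^{-1}(t)$ that contains a line, and a prime divisor $D\subseteq T$ that misses $t$. The closure of $f^{-1}(D)$ is a hypersurface of $\PP^n$ disjoint from that line, which is impossible. So $T$ is a point. By properness $X^0=\PP^n$, and there is a single equivalence class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The set $\mathcal{J}=\{(\omega,x)\mid x\in\Sigma(\omega)\}$ is closed in $V_n\times\PP^n$. Let $\mathcal{I}_j$ be as in the proof of Theorem \ref{main3}. Each fiber of $\mathcal{I}_j\setminus\mathcal{J}$ over $\PP^n$ is locally closed and lies in a translate of $Z_n\setminus\Lambda_n$. By \eqref{bbound},
$$\dim(\mathcal{I}_j\setminus\mathcal{J})\leq\dim V_n+n-2(\delta-n)-1=\dim V_n+3n-1-2\delta.$$
Passing to very general fibers over $V_n$ gives the stated bound.

If $2\delta\geq3n-1$, the set $A(\omega)\setminus\Sigma(\omega)$ is at most countable. It cannot contain a nonempty Zariski open subset of a curve, and this proves (1). If $n\geq3$ and $\delta=2n-2$, then (1) applies. Moreover, since $V_n$ generates $\mathcal{E}$, a general $\omega$ defines a section with finitely many zeros, all of them simple. So $\Sigma(\omega)$ is a finite union of lines, and (2) follows.
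\end{proof}

\section{Projective varieties and Nash manifolds}\label{applications}

\begin{proof}[Proof of Corollary \ref{projective}]
A general choice of $n+1$ sections of $\mathcal{L}$ defines a finite morphism $f:X\to\PP^n$ with $f^*\mathcal{O}(1)=\mathcal{L}$. Take a system $\omega$ as in Theorem \ref{main1}(3). If $C$ were an algebraic integral curve of $f^*\omega$, then $C\to f(C)$ would be generically unramified, and $f(C)$ would be an algebraic integral curve of $\omega$. So $f^*\omega$ has no such curve.

By Proposition \ref{closed} and the properness of $X$, the systems on $X$ that have an algebraic integral curve form a countable union of closed subvarieties. None of them contains $f^*\omega$, so all of them are proper.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nash}]
We may assume that $n\geq2$. Extend the given form to $\R^n$ and approximate it on $M$ by a polynomial form $\sum_jF_j\,dx_j$. Choose $d\geq2n-2$ with $d\geq\deg F_j$ for all $j$. Homogenization makes this form a real point of $V=\oH^0(\PP^n,\Omega^1(d+2))$.

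A proper closed subvariety of $V$ meets the space of real points in a set of measure zero. By Theorem \ref{main1}(3), there are arbitrarily close real points with no algebraic integral curve. Let $\beta$ be the polynomial form on $\R^n$ obtained from one of them by setting $x_0=1$.

The image of a nonconstant semialgebraic $C^1$ path contains a smooth analytic arc, whose Zariski closure in $\PP^n$ is an irreducible curve $C$. If the path is tangent to $\ker\beta$, then $\beta$ vanishes on the tangent lines of $C$ at infinitely many smooth points, and hence at all of them. This contradicts the choice of $\beta$. The last assertion holds because the contact condition is open in the $C^1$ topology.
\end{proof}

\section{Examples in dimension $2$ and $3$}\label{examples}

We conclude with a single very general form of degree $d$, so that $\delta=d+1$. On $\PP^2$ there are three cases.
\begin{itemize}
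\item $d=0$. The integral lines form a pencil and cover the plane.
\item $d=1$. Integral lines exist, but no algebraic integral curve passes through a very general point.
\item $d\geq2$. There is no algebraic integral curve. This is the theorem of \cite{Jo}, which our proof has not used.
\end{itemize}

On $\PP^3$ there are four cases.
\begin{itemize}
\item $d\leq1$. Any two points are joined by a chain of integral lines. For $d=0$ the form is the standard contact form, whose many algebraic integral curves were constructed in \cite{Br}.
\item $d=2$. The integral lines sweep out a surface, and the algebraic integral curves lie in a countable union of surfaces.
\item $d=3$. There are exactly $115$ algebraic integral curves, and they are lines.
\item $d\geq4$. There is no algebraic integral curve.
\end{itemize}

It remains to justify the number $115$. By the proof of Theorem \ref{main2}(2), the number of curves is the degree of $c_4(\mathcal{E})$. Let $\alpha,\beta$ be the Chern roots of $\mathcal{S}^\vee$, and put $\sigma=\alpha+\beta$ and $e=\alpha\beta$. On the Grassmannian of lines in $\PP^3$ we have $\sigma^4=2$ and $\sigma^2e=e^2=1$. Hence
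\begin{align*}
c_4(\mathcal{E})&=(4\alpha+\beta)(3\alpha+2\beta)(2\alpha+3\beta)(\alpha+4\beta)\\
&=(4\sigma^2+9e)(6\sigma^2+e)=48+58+9=115.
\end{align*}

\begin{thebibliography}{RY2}

\bibitem[Ax]{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) 93 (1971), 252--268.

\bibitem[Br]{Br} R. Bryant, \emph{Conformal and minimal immersions of compact surfaces into the $4$-sphere}, J. Differential Geom. 17 (1982), 455--473.

\bibitem[Ca]{Ca} F. Campana, \emph{Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}, Invent. Math. 63 (1981), 187--223.

\bibitem[Ch]{Ch} W.-L. Chow, \emph{\"Uber Systeme von linearen partiellen Differentialgleichungen erster Ordnung}, Math. Ann. 117 (1939), 98--105.

\bibitem[Cl]{Cl} H. Clemens, \emph{Curves on generic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) 19 (1986), 629--636.

\bibitem[CR]{CR} I. Coskun and E. Riedl, \emph{Clustered families and applications to Lang-type conjectures}, Proc. Lond. Math. Soc. (3) 125 (2022).

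\bibitem[CP]{CP} S. C. Coutinho and J. V. Pereira, \emph{On the density of algebraic foliations without algebraic invariant sets}, J. Reine Angew. Math. 594 (2006), 117--135.

\bibitem[dPS]{dPS} \'A. del Pino and T. Shin, \emph{Microflexiblity and local integrability of horizontal curves}, Math. Nachr. (2024), doi:10.1002/mana.202200306.

\bibitem[FL]{FL} W. Fulton and R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981), 271--283.

\bibitem[Gr]{Gr} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem[Jo]{Jo} J.-P. Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.

\bibitem[LS]{LS} A. Lins Neto and M. G. Soares, \emph{Algebraic solutions of one-dimensional foliations}, J. Differential Geom. 43 (1996), 652--673.

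\bibitem[Pa]{Pa} G. Pacienza, \emph{Rational curves on general projective hypersurfaces}, J. Algebraic Geom. 12 (2003), 245--267.

\bibitem[RY1]{RY1} E. Riedl and D. Yang, \emph{Rational curves on general type hypersurfaces}, J. Differential Geom. 116 (2020).

\bibitem[RY2]{RY2} E. Riedl and D. Yang, \emph{Applications of a Grassmannian technique to hyperbolicity, Chow equivalency, and Seshadri constants}, J. Algebraic Geom. 31 (2022).

\bibitem[Vo]{Vo} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996), 200--213; correction, ibid. 49 (1998), 601--611.

\end{thebibliography}

\end{document}
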